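\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\MK}{\mathcal{MK}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Cubic Schr\"odinger systems at and above the threshold]
{Cubic Schr\"odinger systems at and above the threshold, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

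\begin{abstract}
We study systems of $N$ cubic Schr\"odinger equations in $\R^3$ generated by an arbitrary gauge-invariant quartic potential that is positive somewhere. We classify all $H^1$ solutions at the mass-energy threshold, assuming neither radial symmetry, nor finite variance, nor nondegeneracy of the ground states. This covers every real coupling constant in the two-component system of Campos and Pastor. Slightly above the threshold we prove a one-pass theorem, and deduce that each solution scatters, blows up in finite time, or is trapped near the ground states. Close to the ground states, the trapped data form a Lipschitz hypersurface separating the other two behaviors. For a single equation, these results remove the symmetry and decay hypotheses from the theorems of Duyckaerts--Roudenko and Nakanishi--Schlag.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

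We study the system of nonlinear Schr\"odinger equations
\begin{equation}\label{sys}
i\partial_tu+\Delta u+F(u)=0,\qquad u(x,t)\in\C^N,\quad x\in\R^3,
\end{equation}
where $F=\frac14\nabla G$ and $G$ is a real homogeneous polynomial of degree four on $\C^N\simeq\R^{2N}$. Our only assumptions are
\begin{equation}\label{hyp}
G(e^{i\theta}z)=G(z)\quad(\theta\in\R),\qquad \max_{|z|=1}G(z)=1 .
\end{equation}
If $G$ is positive somewhere, the second condition is achieved by multiplying $u$ by a constant. The class therefore contains the scalar equation
\begin{equation}\label{scalar}
i\partial_tq+\Delta q+|q|^2q=0,
\end{equation}
and, for every $\beta\in\R$, the two-component model of nonlinear optics
\begin{equation}\label{beta}
\begin{cases}
i\partial_tu_1+\Delta u_1+(|u_1|^2+\beta|u_2|^2)u_1=0,\\
i\partial_tu_2+\Delta u_2+(|u_2|^2+\beta|u_1|^2)u_2=0.
\end{cases}
\end{equation}

Each $u_0\in H^1=H^1(\R^3;\C^N)$ generates a unique maximal solution $u\in C((-T_*,T^*);H^1)$; see \cite{Caz}. If $T^*<\infty$, then $\|u(t)\|_{H^1}\to\infty$ as $t\to T^*$, and $u$ \emph{blows up in finite positive time}. If $T^*=\infty$ and $e^{-it\Delta}u(t)$ converges in $H^1$, then $u$ \emph{scatters forward}. Set
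\[
M(u)=\int|u|^2,\quad K(u)=\int|\nabla u|^2,\quad P(u)=\int G(u),\quad E(u)=\tfrac12K(u)-\tfrac14P(u).
\]
The mass $M$ and the energy $E$ are conserved. The scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ preserves \eqref{sys} and the products $ME$ and $MK$.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and put $M_0=M(Q)$. Then $K(Q)=3M_0$, $\int Q^4=4M_0$, and $Q$ has energy $E_0=M_0/2$ for \eqref{scalar}. With $\Sph$ the unit sphere of $\C^N$, the \emph{ground states} of \eqref{sys} are the elements of
\[
\cG=\{wQ(\cdot-y):\ w\in\Sigma,\ y\in\R^3\},\qquad \Sigma=\{w\in\Sph:\ G(w)=1\};
\]
see \cite{Correia,Masaki}. For \eqref{beta}, the set $\Sigma$ consists of two circles if $\beta<1$, is a torus if $\beta>1$, and is all of $\Sph$ if $\beta=1$. In general it may be singular, and the ground states may be degenerate. We write
\[
\ME(u)=\frac{M(u)E(u)}{M_0E_0},\qquad \MK(u)=\frac{M(u)K(u)}{3M_0^2}.
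\]

Below the threshold, that is, for $\ME<1$, solutions with $\MK<1$ scatter. This was proved in \cite{HR,DHR} for \eqref{scalar}, in \cite{FP} for \eqref{beta}, and in \cite{MT} for $N$-component systems. Finite-time blow-up for $\MK>1$ long required symmetry or decay. Yang \cite{Yang} recently removed these hypotheses for \eqref{scalar} when $\ME<1$. Liu and Yang \cite{LY} extended his method to other powers and pointed out that it should apply to systems.

At the threshold $\ME=1$, Duyckaerts and Roudenko \cite{DR} constructed two solutions $Q^\pm$ of \eqref{scalar} that converge exponentially to $e^{it}Q$ as $t\to+\infty$. In negative time $Q^-$ scatters and $Q^+$ blows up. They classified the threshold solutions, assuming radial symmetry or finite variance when $\MK>1$. Without this assumption, Gustafson and Inui \cite{GI} obtained an alternative that leaves open the possibility of global unbounded solutions. Campos and Pastor \cite{CP} proved the analogue of \cite{DR} for \eqref{beta} with $\beta>0$, $\beta\ne1$, again for radial or finite-variance data when $\MK>1$.

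If $w\in\Sigma$, then $wq$ solves \eqref{sys} whenever $q$ solves \eqref{scalar}. Our first result says that the solutions $we^{it}Q$ and $wQ^\pm$ are the only exceptional ones, with no further hypothesis.

\begin{teo}[Classification at the threshold]\label{T1}
Assume \eqref{hyp}, and let $u$ solve \eqref{sys} with $u_0\in H^1$ and $\ME(u_0)=1$.
\begin{itemize}
\item[(i)] If $\MK(u_0)<1$, then $u$ is global. It scatters in both time directions, unless $u=wQ^-$ up to symmetries for some $w\in\Sigma$.
\item[(ii)] If $\MK(u_0)=1$, then $u=we^{it}Q$ up to symmetries for some $w\in\Sigma$.
\item[(iii)] If $\MK(u_0)>1$, then $u$ blows up in finite time in both directions, unless $u=wQ^+$ up to symmetries for some $w\in\Sigma$.
\end{itemize}
\end{teo}

The symmetries act on the scalar factor. They are scaling, translations in space and time, and the reversal $q\mapsto\bar q(-t)$.

We next pass beyond the threshold. By scaling we may assume $M(u)=M_0$. Define
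\[
\kappa(f)=K(f)-3M_0,\qquad \delta(f)=|\kappa(f)|,
\]
\[
D(f)=\inf_{w\in\Sph,\,y\in\R^3}\Big\{\|f-wQ(\cdot-y)\|_{H^1}+(1-G(w))^{1/2}\Big\}.
\]
Then $D(f)\le\dist_{H^1}(f,\cG)$, and this distance tends to zero as $D(f)\to0$. Along a solution we write $\kappa(t)$, $\delta(t)$ and $D(t)$.

\begin{teo}[Dynamics above the threshold]\label{T2}
Assume \eqref{hyp}. There are $\eps_0>0$ and $C_*\ge1$ such that the following holds whenever $0<\eps\le\eps_0$, $M(u_0)=M_0$ and $E(u_0)\le E_0+\eps^2$.
\begin{itemize}
\item[(i)] If $t_1<t_2$ and $\delta(t_1),\delta(t_2)\le\eps$, then $\delta(t)+D(t)\le C_*\eps$ on $[t_1,t_2]$.
\item[(ii)] Exactly one of the following occurs: $u$ scatters forward; $u$ blows up in finite positive time; $u$ is \emph{trapped}, meaning that $T^*=\infty$ and $\delta(t)+D(t)\le C_*\eps$ for all large $t$.
\end{itemize}
The same trichotomy holds in negative time.
\end{teo}

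For other masses, we call a solution trapped if its rescaling to mass $M_0$ is trapped.

\begin{teo}[The separating hypersurface]\label{T3}
Assume \eqref{hyp}. There are $\eta>0$ and a Lipschitz function $\mu$ on $\mathcal N=\{f\in H^1:\dist_{H^1}(f,\cG)<\eta\}$, equal to $1$ on $\cG$, with the following property. For $f\in\mathcal N$ and $s>0$, the solution with data $sf$ scatters forward if $s<\mu(f)$, is trapped if $s=\mu(f)$, and blows up in finite positive time if $s>\mu(f)$.

Moreover, all nine combinations of a backward and a forward behavior occur for data arbitrarily close to $\cG$.
\end{teo}

Nakanishi and Schlag \cite{NS} proved the one-pass theorem and the nine-set classification for \emph{radial} solutions of \eqref{scalar}, where trapped solutions also scatter to solitons. Beceanu's theorem on the center-stable manifold \cite{Bec} lets us recover this last property without symmetry.

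\begin{cor}\label{C4}
If $N=1$ and $\eps_0$ is small enough, every trapped solution satisfies
\[
u(t)=e^{i(\gamma(t)+\xi(t)\cdot x)}\alpha(t)Q\big(\alpha(t)(x-y(t))\big)+e^{it\Delta}u_++o(1)\quad\text{in }\dot H^{1/2}
\]
as $t\to+\infty$, for some $u_+\in\dot H^{1/2}$ and parameters such that $\alpha(t)$ and $\xi(t)$ converge.
\end{cor}

To our knowledge, Theorem \ref{T1}(iii) and Theorem \ref{T2} are new even for \eqref{scalar}. The order $\eps$ in Theorem \ref{T2} is optimal, and Corollary \ref{C4} is false for general systems; see Remark \ref{sharp}. We do not determine the asymptotics of trapped solutions above the threshold when $N\ge2$, and $\eps_0$ is not explicit.

Three points in the proofs deserve mention. First, we modulate over the whole sphere $\Sph$ instead of $\Sigma$. The energy controls $1-G(w)$, and the gradient of a nonnegative smooth function is controlled by its square root. This replaces every nondegeneracy assumption. Second, for $\kappa>0$ we use the adaptive virial multiplier of Yang \cite{Yang}, in the $H^1$ setting of \cite{LY}. Those papers absorb the errors with a fixed gap below the threshold, which is not available here. We tie the scale of the multiplier to $\eps$, localize the errors, and use a centering identity to show that the virial has size $O(\eps)$ where $\delta=\eps$. Third, for $\kappa<0$ we show that almost returning orbits converge to a time-reversed $wQ^-$, which does not return. We also use the integrated virial estimates of \cite{DR}, the interaction Morawetz argument of Dodson and Murphy \cite{DM}, and a classical invariant cone argument as in \cite{BJ}.

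Section \ref{S2} collects notation and known results, and Section \ref{S3} treats the linearized flow. Sections \ref{S4} and \ref{S5} contain the variational and modulation estimates. Section \ref{S6} identifies the threshold solutions that stay near $\cG$. Section \ref{S7} studies solutions of high and low kinetic energy, and Section \ref{S8} proves the main results.

\section{Notation and preliminaries}\label{S2}

We write $\langle z,z'\rangle=\operatorname{Re}\sum z_k\bar z_k'$ and $(f,g)=\int\langle f,g\rangle$. The symbol $\|\cdot\|$ denotes the $H^1$ norm, and $\|\cdot\|_r$ the $L^r$ norm. Implicit constants depend only on $G$ unless indicated. If $u$ solves \eqref{sys}, then $\bar u(-t)$ solves the system associated with $G(\bar z)$, which also satisfies \eqref{hyp}. We choose all constants to work for both systems, so forward statements also hold backward.

Let $W(z)=|z|^4-G(z)\ge0$. For $z\in\Sph$ and a small fixed $\tau>0$, Taylor's formula gives $0\le W(z-\tau\nabla W(z))\le W(z)-\frac\tau2|\nabla W(z)|^2$. Hence $|\nabla W(z)|\lesssim|z|W(z)^{1/2}$ on $\C^N$. Since $F(w)-w=-\frac14\nabla W(w)$ on $\Sph$, we obtain
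\begin{equation}\label{glaeser}
|F(w)-w|\lesssim W(w)^{1/2}\ \ (w\in\Sph),\qquad |W(z)^{1/2}-W(z')^{1/2}|\lesssim(|z|+|z'|)|z-z'|.
\end{equation}
In particular, $F(\alpha w)=|\alpha|^2\alpha w$ for $w\in\Sigma$ and $\alpha\in\C$. The map $(w,y)\mapsto wQ(\cdot-y)$ is a smooth embedding of $\Sph\times\R^3$, and in both $L^2$ and $H^1$ the distance between two images is comparable to $\min\{1,|w-w'|+|y-y'|\}$. The function $D$ is $1$-Lipschitz, and its infimum is attained when it is small.

Weinstein's inequality \cite{W83}, applied to $|f|$, gives
\begin{equation}\label{GN}
P(f)\le\|f\|_4^4\le\tfrac43\MK(f)^{1/2}K(f),\qquad \ME\ge3\MK-2\MK^{3/2}.
\end{equation}
We shall also use the identity
\begin{equation}\label{pohoz}
2K-\tfrac32P=6(E-E_0)-\kappa .
\end{equation}

For a time interval $I$, let $X(I)=L^8_IL^4_x$ and $Y(I)=L^\infty_IH^1_x\cap L^{8/3}_IW^{1,4}_x$. We have
\begin{equation}\label{prod}
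\|fg\|\lesssim\|f\|_{W^{1,4}}\|g\|,\qquad \|f_1f_2f_3\|_{L^1_IH^1}\lesssim|I|^{1/4}\prod_j\|f_j\|_{Y(I)} .
\end{equation}
Together with the Strichartz estimates, these give the usual local theory. On compact time intervals the solution depends smoothly in $Y$ on the data, and is Lipschitz stable under forcing terms that are small in $L^1_tH^1_x$. Weak solutions in $L^\infty_tH^1_x$ are unique \cite[Chapter 4]{Caz}.

The dispersive estimate and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{HLS}
\Big\|\int_{I\cap\{s<t\}}e^{i(t-s)\Delta}F(u(s))\,ds\Big\|_{X(\R)}\lesssim\|u\|_{X(I)}^3 .
\end{equation}
Also $\|e^{it\Delta}f\|_{X(\R)}\lesssim\|f\|$ and $\|F(u)\|_{L^{8/5}_tW^{1,4/3}_x}\lesssim\|u\|_X^2\|u\|_Y$. The standard continuity argument yields the following.

\begin{lemma}\label{small}
If $\nu(T):=\|e^{i(t-T)\Delta}u(T)\|_{X([T,\infty))}$ is sufficiently small, then $u$ scatters forward and $\|u\|_{X([T,\infty))}\le2\nu(T)$. Conversely, if $u$ scatters forward, then $\nu(T)\to0$ and $\|u(T)\|_4\to0$ as $T\to\infty$. In particular, the forward scattering data form an open subset of $H^1$.
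\end{lemma}

The densities $\rho=|u|^2$ and $p=\operatorname{Im}\sum_k\bar u_k\nabla u_k$ satisfy, in the sense of distributions,
\begin{equation}\label{laws}
\partial_t\rho=-2\dv p,\qquad \partial_tp_j=-2\sum_k\partial_k\langle\partial_ju,\partial_ku\rangle+\tfrac12\partial_j\big(\Delta\rho+G(u)\big).
\end{equation}
For a smooth compactly supported vector field $\Psi$, let $B_\Psi(u)=\iint\Psi(x-x')\cdot p(x)\rho(x')\,dx\,dx'$. By \eqref{laws}, $\frac d{dt}B_\Psi(u)=\cV_\Psi(u)$, where
\begin{equation}\label{V}
\begin{split}
\cV_\Psi(u)={}&2\sum_{j,k}\iint\partial_k\Psi_j(x-x')\big[\langle\partial_ju,\partial_ku\rangle(x)\rho(x')-p_j(x)p_k(x')\big]\\
&-\frac12\iint\big[\dv\Psi(x-x')G(u(x))+\Delta\dv\Psi(x-x')\rho(x)\big]\rho(x').
\end{split}
\end{equation}
This expression also makes sense for the field $\mathrm{id}(x)=x$, for which
\begin{equation}\label{Vid}
\cV_{\rm id}=M\big(2K-\tfrac32P\big)-2\Big|\int p\,\Big|^2 .
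\end{equation}

Finally, we recall what we need about the scalar special solutions.

\begin{teo}[{\cite[Theorem 2 and Section 7]{DR}}]\label{TDR}
There are solutions $Q^\pm$ of \eqref{scalar}, with mass $M_0$ and energy $E_0$, such that $\|Q^\pm(t)-e^{it}Q\|\to0$ exponentially as $t\to+\infty$, and $\pm\kappa(Q^\pm(t))>0$ throughout their lifespans. The solution $Q^+$ blows up in finite negative time, while $Q^-$ is global and scatters backward. Any solution $q$ of \eqref{scalar} such that $\|q(t)-e^{it}Q\|\to0$ exponentially equals $e^{it}Q$ or $e^{-it_0}Q^\pm(t+t_0)$ for some $t_0\in\R$.
\end{teo}

\section{The linearized equation}\label{S3}

Let $L_+=1-\Delta-3Q^2$ and $L_-=1-\Delta-Q^2$. By \cite{W85,Kwong}, $L_-\ge0$ has kernel spanned by $Q$, and $L_+$ has exactly one negative eigenvalue and kernel spanned by the $\partial_jQ$. Since $L_+Q=-2Q^3$, the operator $L_+$ is nonnegative on $\{Q^3\}^\perp$. Consequently,
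\begin{equation}\label{coer}
(L_-z,z)\ge c\|z\|^2-C\Big|\int Qz\Big|^2,\qquad (L_+a,a)\ge c\|a\|^2-C(a,Q^3)^2
\end{equation}
for all $z\in H^1$ and all real scalar $a\in H^1$ orthogonal to $\nabla Q$.

Define $\cH_0(f_1+if_2)=L_+f_1+iL_-f_2$, so that $\ker\cH_0$ is the real span of $iQ$ and the $\partial_jQ$. We use the following facts from \cite[Section 2]{DR}. There are $e_0>0$ and Schwartz functions $\cY_\pm$ with
\[
-i\cH_0\cY_\pm=\pm e_0\cY_\pm,\qquad(\cH_0\cY_\pm,\cY_\pm)=0,\qquad(\cH_0\cY_+,\cY_-)\ne0 .
\]
Moreover, $(\cH_0f,f)\gtrsim\|f\|^2$ if $f$ is orthogonal to $\cH_0\cY_+$, to $\cH_0\cY_-$ and to $\ker\cH_0$.

Let $\Theta=wQ(\cdot-y)\in\cG$. Writing $u=e^{it}(\Theta+h)$ and linearizing gives
\[
\partial_th=-i\cH_\Theta h,\qquad \cH_\Theta=1-\Delta-F'(\Theta),
\]
where $F'$ is the real differential of $F$. This equation generates a group $S_\Theta(t)$ on $H^1$ that preserves the symmetric form $(\cH_\Theta\,\cdot,\cdot)$. Let $V_w$ be the orthogonal complement of $\C w$ in $\C^N$, and set
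\[
\ell_\Theta(h)=\big(h,\,w\,(\cH_0\cY_-)(\cdot-y)\big).
\]

\begin{lemma}\label{lin}
The following hold uniformly for $\Theta,\Theta'\in\cG$.
\begin{itemize}
\item[(i)] $S_\Theta(t)$ preserves $V_w$-valued functions, and $\|S_\Theta(t)z\|\lesssim(1+|t|)\|z\|$ for such functions.
\item[(ii)] For $t\ge0$ we have $\ell_\Theta(S_\Theta(t)h)=e^{e_0t}\ell_\Theta(h)$ and
\[
\|S_\Theta(t)h\|\le C_1(1+t)\|h\|+C_1e^{e_0t}|\ell_\Theta(h)|.
\]
\item[(iii)] $c_0:=|\ell_\Theta(\Theta)|$ is a positive constant. Also $|\ell_\Theta(\Theta'-\Theta)|\lesssim\|\Theta'-\Theta\|^2$ and $|\ell_\Theta(h)-\ell_{\Theta'}(h)|\lesssim\|\Theta-\Theta'\|\|h\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $y=0$. Differentiating $F(\alpha w)=|\alpha|^2\alpha w$ gives $F'(w)w=3w$ and $F'(w)iw=iw$. Being symmetric, $F'(w)$ restricts to a map $\Gamma$ of $V_w$. The Hessian of $W$ at its minimum point $w$ equals $4(I-\Gamma)$ on $V_w$, so $I-\Gamma\ge0$. For scalar $f$ and $V_w$-valued $z$,
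\[
\cH_\Theta(fw+z)=(\cH_0f)w+L_-z+Q^2(I-\Gamma)z .
\]

(i) The conserved quantity $(L_-z,z)+(Q^2(I-\Gamma)z,z)$ is a sum of two nonnegative terms, so both are $O(\|z(0)\|^2)$ for all times. Hence
\[
\Big|\frac d{dt}\int Qz\Big|=\Big|\int Q^3(I-\Gamma)z\Big|\lesssim\|z(0)\|,
\]
and \eqref{coer} gives the bound.

(ii) The identity follows from the invariance of the form. By (i), it remains to estimate the scalar part. Write $f=\alpha_+\cY_++\alpha_-\cY_-+f_c$ with $(\cH_0\cY_\pm,f_c)=0$. The flow preserves this splitting, and $\alpha_+$ is a constant multiple of $\ell_\Theta(fw)$. Write $f_c=k+f_\perp$, with $k$ the $L^2$ projection of $f_c$ on $\ker\cH_0$. Conservation of $(\cH_0f_\perp,f_\perp)$ bounds $\|f_\perp(t)\|$ by $C\|f(0)\|$. The derivative $\partial_tk$ is the projection of $-i\cH_0f_\perp$, so it obeys the same bound.

(iii) If $\alpha_+=0$, then $(\cH_0f,f)=(\cH_0f_\perp,f_\perp)\ge0$. Since $(\cH_0Q,Q)<0$, we get $c_0>0$. The functional $\ell_\Theta$ annihilates $iwQ$, $w\partial_jQ$ and $V_wQ$. These span the tangent space at $\Theta$ to $\{w'Q(\cdot-y'):w'\in\Sph,\ y'\in\R^3\}$, which gives the quadratic bound. The last bound holds because $\cH_0\cY_-$ is a Schwartz function.
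\end{proof}

\section{Variational characterization of the ground states}\label{S4}

\begin{prop}\label{var}
There are $\delta_1,C_0>0$ such that, if $M(f)=M_0$, $E(f)\le E_0+\eps^2$, $0\le\eps\le\delta_1$ and $\delta(f)\le\delta_1$, then
\begin{equation}\label{Ddelta}
D(f)\le C_0(\delta(f)+\eps).
\end{equation}
Moreover, if $M(f)=M_0$ and $D(f)$ is small, then
\begin{equation}\label{easy}
\delta(f)+\|p\|_1\lesssim D(f),\qquad|E(f)-E_0|\lesssim D(f)^2 .
\end{equation}
\end{prop}

\begin{proof}
We first show that $D(f)\to0$ as $\delta(f)+\eps\to0$. Let $M(f_n)=M_0$, $K(f_n)\to3M_0$ and $\limsup E(f_n)\le E_0$. Then $\liminf P(f_n)\ge4M_0$, so $|f_n|$ is an optimizing sequence for Weinstein's inequality, with $K(|f_n|)\to3M_0$. By concentration-compactness \cite{Lions} and the uniqueness of $Q$ \cite{Kwong}, after translation and extraction $|f_n|\to Q$ in $H^1$. A weak limit of $f_n$ then has the form $Q\omega$ with $|\omega|=1$, and
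\[
3M_0\ge K(Q\omega)=3M_0+\int Q^2|\nabla\omega|^2 .
\]
So $\omega$ is constant and the convergence is strong. Finally $P(Q\omega)\ge4M_0$ forces $\omega\in\Sigma$.

Now let $M(f)=M_0$ and $f(\cdot+y)=wQ+h$, with $w\in\Sph$ and $\|h\|\le1$. Write $h=aw+z$, with $a$ real and $\langle z,w\rangle=0$. Expanding $\frac12K+\frac12M-\frac14\|\cdot\|_4^4$ at its critical point $wQ$ gives
\begin{equation}\label{expand}
E(f)-E_0=\tfrac12(L_+a,a)+\tfrac12(L_-z,z)+\tfrac14\int W(f)+O(\|h\|^3).
\end{equation}
By \eqref{glaeser},
\begin{equation}\label{Wcomp}
\int W(f)\lesssim W(w)+\|h\|^2,\qquad W(w)\lesssim\int W(f)+\|h\|^2 .
\end{equation}
Choosing $(w,y)$ to realize $D(f)$ proves \eqref{easy}, since $wQ$ has zero momentum density.

For \eqref{Ddelta}, choose instead $(w,y)\in\Sph\times\R^3$ to minimize $\|h\|_2$. By the first step, $\|h\|$ is small when $\delta_1$ is. Minimality gives $\int Qz=0$ and $a\perp\nabla Q$. Expanding $M(f)$ and $K(f)$, and using $Q^3=Q-\Delta Q$, we find $(a,Q^3)=\kappa(f)/2+O(\|h\|^2)$. Thus \eqref{coer} and \eqref{expand} yield $\|h\|^2+\int W(f)\lesssim\delta(f)^2+\eps^2$. We conclude by \eqref{Wcomp}.
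\end{proof}

\section{Modulation theory}\label{S5}

We begin with a statement on unit time intervals, which replaces the usual modulation equations.

\begin{lemma}\label{unit}
There is $d_0>0$ such that, if $D(s)\le d_0$, then $u$ exists on $[s-1,s+1]$ and
\[
\|e^{-it}u(t)-e^{-is}u(s)\|\lesssim D(s)\qquad(|t-s|\le1).
\]
If $\Theta\in\cG$ and $\|e^{-is}u(s)-\Theta\|\le d_0$, then $\|e^{-it}u-\Theta\|_{Y([s,s+1])}\lesssim\|e^{-is}u(s)-\Theta\|$.
\end{lemma}

\begin{proof}
Let $(w,y)$ realize $D(s)$. The function $e^{i(t-s)}wQ(\cdot-y)$ solves \eqref{sys} up to the error $e^{i(t-s)}Q^3(\cdot-y)(F(w)-w)$. By \eqref{glaeser}, this error is $O(D(s))$ in $H^1$. The first claim follows from stability, and the second from comparison with the exact solution $e^{it}\Theta$.
\end{proof}

We take $d_0$ so small that \eqref{easy} holds for $D\le d_0$, and that $d_0\le\frac12\|Q\|_{L^2(|x|\le1)}$.

\begin{prop}\label{mod}
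There is $\delta_0\in(0,\delta_1]$, with $2C_0\delta_0\le d_0$, such that the following holds. Let $M(u)=M_0$ and $E(u)\le E_0+\eps^2$ with $\eps\ge0$. If $\delta(t)>0$ and $\eps\le\delta(t)\le\delta_0$ on $[t_1,t_2]$, then
\begin{gather}
\int_{t_1}^{t_2}\delta(t)\,dt\lesssim\delta(t_1)+\delta(t_2),\label{m1}\\
\delta(t_2)+\|e^{-it_2}u(t_2)-e^{-it_1}u(t_1)\|\lesssim\delta(t_1)+\int_{t_1}^{t_2}\delta(t)\,dt .\label{m2}
\end{gather}
\end{prop}

\begin{proof}
On this interval $\kappa$ has constant sign and $D\le2C_0\delta\le d_0$. Fix $\Phi\in C_c^\infty(\R^3)$ equal to $1$ on the unit ball. For $R\ge1$, let $\Psi=x\Phi(x/R)$ and $b(t)=B_\Psi(u(t))$. By \eqref{pohoz}, \eqref{Vid} and \eqref{easy},
\[
|b|\lesssim RD,\qquad b'=-M_0\kappa+O(D^2)+\cV_{\Psi-\rm id}(u).
\]
The kernels in $\cV_{\Psi-\rm id}$ are bounded uniformly in $R$, and vanish for $|x-x'|<R$.

Write $u=wQ(\cdot-y)+h$, where $(w,y)$ realizes $D$. The number $\cV_{\Psi-\rm id}(wQ(\cdot-y))$ is an affine function of $G(w)$ with bounded coefficients. It vanishes when $G(w)=1$, because $\cV_\Psi$ and $\cV_{\rm id}$ both vanish on standing waves. Hence it is $O(D^2)$. Each term of $\cV_{\Psi-\rm id}(u)$ that is linear in $h$ contains a factor $Q$ or $\nabla Q$ at both $x-y$ and $x'-y$, and one of these points lies outside the ball of radius $R/2$. These terms are therefore $o_{R\to\infty}(1)\|h\|$. The remaining terms are $O(\|h\|^2)$. Choosing first $R$ large and then $\delta_0$ small, we get $|b'+M_0\kappa|\le\frac12M_0\delta$. Integration gives \eqref{m1}.

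For \eqref{m2}, divide $[t_1,t_2]$ into an initial interval of length at most one, followed by unit intervals $I$. By Lemma \ref{unit}, the increment of $e^{-it}u(t)$ is $O(\delta(t_1))$ on the first interval, and is $O(\min_I\delta)=O(\int_I\delta)$ on each $I$. Sum these bounds, and use that $K$ is Lipschitz on bounded sets.
\end{proof}

\section{Threshold solutions that stay near the ground states}\label{S6}

\begin{prop}\label{stay}
Let $M(u)=M_0$, $E(u)=E_0$, $T^*=\infty$, and $\delta(t)\le\delta_0$ for all large $t$. Then $u(x,t)=wq(x-y,t)$, where $w\in\Sigma$, $y\in\R^3$, and $q$ is $e^{it}Q$ or a time translate of $Q^+$ or $Q^-$.
\end{prop}

\begin{proof}
If $\delta$ vanishes at some time, then \eqref{Ddelta} shows that $u$ is a standing wave. Assume that it never does, and apply Proposition \ref{mod} with $\eps=0$.

\emph{Step 1: exponential convergence.} By \eqref{m1}, $\delta$ is integrable near $+\infty$. Letting $t_2\to\infty$ along a sequence on which $\delta\to0$, we see that $\Lambda(t)=\int_t^\infty\delta$ satisfies $\Lambda\lesssim-\Lambda'$. Hence $\Lambda(t)\le Ce^{-ct}$. Each interval $[t-1,t]$ contains a time $t_1$ with $\delta(t_1)\le\Lambda(t-1)$. Thus \eqref{m2} shows that $\delta(t)\to0$ and that $e^{-it}u(t)$ converges exponentially in $H^1$. The limit $\Theta$ belongs to $\cG$ by \eqref{Ddelta}, and after a translation $\Theta=wQ$. Put $h=e^{-it}u-\Theta$. By Lemma \ref{unit},
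\begin{equation}\label{hdecay}
\|h\|_{Y([t,t+1])}\le Ce^{-ct}\qquad\text{for large }t.
\end{equation}

\emph{Step 2: reduction to the scalar equation.} Let $\Pi$ be the orthogonal projection on $V_w$, and write $e^{-it}u=fw+z$ with $z=\Pi h$. Since $\Pi F(fw)=0$,
\[
\partial_tz=-i\cH_\Theta z+ir,\qquad r=\int_0^1\Pi\big[F'(fw+sz)-F'(Qw)\big]z\,ds .
\]
The map $F'$ is quadratic, so \eqref{prod} gives $\|r\|\lesssim\gamma\|z\|$ with $\gamma=\|h\|_{W^{1,4}}+\|h\|_{W^{1,4}}^2$. By \eqref{hdecay} and Lemma \ref{lin}(i), we have $S_\Theta(t-T)z(T)\to0$ as $T\to\infty$. Duhamel's formula therefore gives, for large $t$,
\[
\|z(t)\|\lesssim\int_t^\infty(1+s)\gamma(s)\|z(s)\|\,ds .
\]
The function $(1+s)\gamma(s)$ is integrable at infinity, by \eqref{hdecay}. For large $T$ we obtain $\sup_{t\ge T}\|z\|\le\frac12\sup_{t\ge T}\|z\|$, so $z=0$ on $[T,\infty)$. By uniqueness, $u=wq$ on its whole lifespan, where $q$ solves \eqref{scalar} and converges exponentially to $e^{it}Q$. Apply Theorem \ref{TDR}, absorbing the constant phase into $w$.
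\end{proof}

\section{Behavior of solutions near the mass-energy threshold}\label{S7}

Throughout this section, $M(u)=M_0$ and $E(u)\le E_0+\eps^2$ with $\eps>0$.

\subsection{High kinetic energy}

The aim of this subsection is the following result.

\begin{prop}\label{high}
If $\eps$ is small enough, the following hold.
\begin{itemize}
\item[(i)] If $\kappa\ge\eps$ on $[t_1,T^*)$, then $T^*<\infty$.
\item[(ii)] If $\kappa\ge\eps$ on $[t_1,t_2]$, with equality at both endpoints, then $\kappa\lesssim\eps$ on $[t_1,t_2]$.
\end{itemize}
\end{prop}

We first construct a multiplier on the line. Let $m=g^2$, with $0\le g\in H^1(\R)$ and $\int m=M_0$. Define
\[
\sigma(x)=\int_{-\infty}^xm,\qquad A_r(x)=2\int_0^1(1-s)m(x+sr)\,ds,\qquad\lambda(x)=\sup_{r\in\R}A_r(x)\ge m(x).
\]
We denote by $f^*$ the uncentered Hardy--Littlewood maximal function of $f$. The construction below, and the arguments for (a)--(c), are due to Yang \cite{Yang}; see also \cite{LY}. We include the proof because we need the pointwise form of (b) and the additional identity (d).

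\begin{lemma}\label{mult}
Let $0<\theta_0<\theta_1$ and $L=\log(\theta_1/\theta_0)$. To each such $m$ one can associate $\psi\in C^1(\R)$ so that:
\begin{itemize}
\item[(a)] $|\psi|\le M_0/\theta_0$ and $0\le\psi'\le1$, with $\psi'=1$ on $\{\lambda>\theta_1\}$;
\item[(b)] $\psi''\in L^2$, and $|\psi''m'|\le12L^{-1}|g'|(g')^*\mathbf 1_{\{\lambda\le\theta_1\}}$ a.e.;
\item[(c)] if $\tilde m$ is another such density and $\sigma-\tilde\sigma\in L^2$, then
\[
\|\psi-\tilde\psi\|_2\le\theta_0^{-1}\|\sigma-\tilde\sigma\|_2,\qquad\int(\psi-\tilde\psi)(\sigma-\tilde\sigma)\ge0;
\]
\item[(d)] $\int\psi\,m=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\theta>0$, let $f(x)=x^2/2-\theta^{-1}\int_0^x\sigma$, and let $v\ge0$ be the difference between $f$ and its convex envelope. We have $v(x)=0$ exactly when the tangent to $f$ at $x$ lies below $f$. Since
\[
f(x+r)-f(x)-rf'(x)=\tfrac12r^2\big(1-A_r(x)/\theta\big),
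\]
it follows that $\Omega:=\{v>0\}=\{\lambda>\theta\}$. This open set is bounded, because $A_r\le2M_0/|r|$ and $m$ vanishes at infinity. On each component of $\Omega$ the envelope is affine and tangent to $f$ at both ends. So $v=v'=0$ at the ends, and $v''=1-m/\theta$ inside. Setting $v'=0$ off $\Omega$, we obtain
\[
\phi_\theta(x):=\frac{\sigma(x)}\theta+v'(x)=\int_{-\infty}^x\chi_\theta,\qquad \chi_\theta=\mathbf 1_\Omega+\frac m\theta\mathbf 1_{\R\setminus\Omega}\in[0,1].
\]
In particular $0\le\phi_\theta\le M_0/\theta$. Define
\[
\psi=\frac1L\int_{\theta_0}^{\theta_1}\Big(\phi_\theta-\frac{M_0}{2\theta}\Big)\frac{d\theta}\theta .
\]
Property (a) is immediate. Since $(1-\chi_\theta)v=0$, integration by parts gives
\[
\int(\phi_\theta-\tilde\phi_\theta)(v'-\tilde v')=-\int\big[(1-\tilde\chi_\theta)v+(1-\chi_\theta)\tilde v\big]\le0 .
\]
Thus $\theta\|\phi_\theta-\tilde\phi_\theta\|_2^2\le\int(\phi_\theta-\tilde\phi_\theta)(\sigma-\tilde\sigma)$, and (c) follows by averaging. On each component of $\Omega$ we have $\int v'm=\theta\int v'(1-v'')=0$. Hence $\int\phi_\theta m=\theta^{-1}\int\sigma m=M_0^2/(2\theta)$, which proves (d).

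It remains to prove (b). Since $|A_r'|\le2(m')^*\in L^2$ for every $r$, the supremum $\lambda$ is locally absolutely continuous. We claim that
\begin{equation}\label{lam}
|\lambda'|\le4\sqrt\lambda\,(g')^*\quad\text{a.e.}
\end{equation}
The supremum defining $\lambda(x)$ is attained at some $r$. At almost every $x$ we then have $\lambda'(x)=A_r'(x)$, because $\lambda-A_r$ has a minimum at $x$. If $r=0$, this equals $2gg'$ and the claim holds. Otherwise, let $\bar m$ be the mean of $m$ between $x$ and $x+r$. A direct computation gives
\[
\partial_rA_r=\tfrac2r(\bar m-A_r),\qquad A_r'=\tfrac2r(\bar m-m(x)).
\]
Maximality gives $\bar m=\lambda(x)$, so $g=\sqrt{\lambda(x)}$ somewhere between $x$ and $x+r$. Therefore
\[
|\lambda'(x)|\le\frac{4\sqrt{\lambda(x)}}{|r|}\big(\sqrt{\lambda(x)}-g(x)\big)\le4\sqrt{\lambda(x)}\,(g')^*(x),
\]
which is \eqref{lam}.

With $\tau=\min\{\theta_1,\max\{\lambda,\theta_0\}\}$, we have $L\psi'=\log(\tau/\theta_0)+m(\tau^{-1}-\theta_1^{-1})$. Hence
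\[
L\psi''=(1-m/\tau)\tau'/\tau+m'(\tau^{-1}-\theta_1^{-1}).
\]
This vanishes on $\{\lambda>\theta_1\}$. Elsewhere $m\le\lambda\le\tau$, so $|m'|\le2\sqrt\tau|g'|$ and $L|\psi''|\le6\tau^{-1/2}(g')^*$. This proves (b).
\end{proof}

For $j=1,2,3$, let $m_j(x_j,t)$ and $\pi_j(x_j,t)$ be the integrals of $\rho$ and $p_j$ over the other two coordinates. Then $g_j=\sqrt{m_j}\in H^1(\R)$, and $|g_j'|^2$ is at most the integral of $|\partial_ju|^2$ over the corresponding plane. Let $\sigma_j,\lambda_j,\psi_j$ be associated with $m_j$, and set
\[
J(t)=\sum_{j=1}^3\int\psi_j\pi_j\,dx_j,\qquad Z_j(t)=\{x\in\R^3:\lambda_j(x_j,t)\le\theta_1\}.
\]

\begin{lemma}\label{virial}
The function $J$ is continuous and $|J|\lesssim\theta_0^{-1}K^{1/2}$. At every time, its upper right derivative satisfies
\[
\frac{d^+J}{dt}\le6\eps^2-\kappa+C\Big(\theta_1+\frac1L\Big)K^{1/2}\sum_j\|\nabla u\|_{L^2(Z_j)} .
\]
\end{lemma}

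\begin{proof}
The bound on $J$ follows from (a). The $L^\infty_{x_j}L^2$ norm of $u$ is controlled by $\|u\|$, so $\pi_j$ and $m_j'$ are continuous in time with values in $L^1\cap L^2$. By \eqref{laws}, $\sigma_j(t+s)-\sigma_j(t)=-2\int_t^{t+s}\pi_j$. So (c) gives $\|\psi_j(t+s)-\psi_j(t)\|_2=O(s)$, and $J$ is continuous. As $s\downarrow0$,
\[
\pi_j(t+s)=-\frac{\sigma_j(t+s)-\sigma_j(t)}{2s}+o(1)\quad\text{in }L^2 .
\]
Using (c) again, we get $\int(\psi_j(t+s)-\psi_j(t))\pi_j(t+s)\le o(s)$.

We may therefore freeze the multiplier at time $t$ and test the second law in \eqref{laws} against it. This is justified by cutting off and mollifying, since $\psi_j$ and $\psi_j'$ are bounded and uniformly continuous and $\psi_j''\in L^2$. We obtain
\[
\frac{d^+J}{dt}\le\sum_j\Big\{\int_{\R^3}\psi_j'\big(2|\partial_ju|^2-\tfrac12G(u)\big)+\frac12\int_\R\psi_j''m_j'\Big\}.
\]
By (a) and $G(u)\le|u|^4$, the first integrals sum to at most $2K-\frac32P+\frac12\sum_j\int_{Z_j}|u|^4$. On each plane in $Z_j$ the mass is at most $\theta_1$, so the two-dimensional Gagliardo--Nirenberg inequality gives $\int_{Z_j}|u|^4\lesssim\theta_1\|\nabla u\|_{L^2(Z_j)}^2$. By (b) and the maximal inequality, $\int|\psi_j''m_j'|\lesssim L^{-1}K^{1/2}\|\nabla u\|_{L^2(Z_j)}$. We conclude by \eqref{pohoz}.
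\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Take $\theta_1=\eps$ and $\theta_0=e^{-L}\eps$. We claim that
\begin{equation}\label{tail}
K^{1/2}\|\nabla u\|_{L^2(Z_j)}\lesssim\kappa\qquad\text{whenever }\kappa\ge\eps,
\end{equation}
uniformly in $L$ and in small $\eps$. If $\kappa\ge\delta_0$, this follows from $K\lesssim\kappa$. Otherwise, $u=wQ(\cdot-y)+h$ with $\|h\|\le2C_0\kappa\le d_0$, so $\int_{|x_j-y_j|\le1}m_j\gtrsim1$. Given $x_j$, at least half of this mass lies on one side of $x_j$. Taking $r$ directed to that side, with $|r|=2(1+|x_j-y_j|)$, we get $\lambda_j(x_j)\gtrsim(1+|x_j-y_j|)^{-1}$. Hence $|x-y|\gtrsim1/\eps$ on $Z_j$. The exponential decay of $\nabla Q$ then gives $\|\nabla u\|_{L^2(Z_j)}\lesssim e^{-c/\eps}+\|h\|\lesssim\kappa$, which proves \eqref{tail}.

Fix $L$ large, independently of $\eps$. For small $\eps$, Lemma \ref{virial} and \eqref{tail} give $d^+J/dt\le-\kappa/2$ whenever $\kappa\ge\eps$. Since $J$ and $\kappa$ are continuous,
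\begin{equation}\label{mono}
\frac12\int_{t_1}^t\kappa\le J(t_1)-J(t)\qquad\text{if }\kappa\ge\eps\text{ on }[t_1,t].
\end{equation}

(i) Suppose $T^*=\infty$. Then $I(t)=\frac12\int_{t_1}^t\kappa-J(t_1)$ tends to $+\infty$, and $I\le-J\le C_\eps\kappa^{1/2}$. Thus $I'\ge c_\eps I^2$ for large $t$, which is impossible on a half-line.

(ii) We show that $|J|\lesssim\eps$ at any time when $\kappa=\eps$. At such a time $u=wQ(\cdot-y)+h$ with $\|h\|\lesssim\eps$. The function $\psi_j$ is $1$-Lipschitz and is $O(1/\eps)$. By (d),
\[
M_0|\psi_j(y_j)|=\Big|\int\big(\psi_j(y_j)-\psi_j(x_j)\big)|u|^2dx\Big|\lesssim\int|x|Q^2+\eps^{-1}\|h\|^2\lesssim1 .
\]
Hence $|\psi_j(x_j)|\lesssim\min\{1+|x-y|,\eps^{-1}\}$. Moreover,
\[
|p|\le Q(\cdot-y)|\nabla h|+|\nabla Q(\cdot-y)||h|+|h||\nabla h| .
\]
Therefore $|J|\lesssim\|h\|+\eps^{-1}\|h\|^2\lesssim\eps$, as claimed.

Now \eqref{mono} gives $\int_{t_1}^{t_2}\kappa\lesssim\eps$. By \eqref{m2}, $\kappa(t)\le C\eps$ as long as $\kappa\le\delta_0$ on $[t_1,t]$. If $C\eps<\delta_0$, continuity extends this bound to all of $[t_1,t_2]$.
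\end{proof}

\subsection{Low kinetic energy}

Here is the counterpart of Proposition \ref{high}.

\begin{prop}\label{low}
If $\eps$ is small enough, the following hold.
\begin{itemize}
\item[(i)] If $\kappa\le-\eps$ on $[t_1,T^*)$, then $u$ scatters forward.
\item[(ii)] If $\kappa\le-\eps$ on $[t_1,t_2]$, with equality at both endpoints, then $\delta\lesssim\eps$ on $[t_1,t_2]$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of \textup{(i)}]
We adapt the argument of \cite{DM}. Take $t_1=0$. The solution is bounded in $H^1$, so $T^*=\infty$.

Define $\gamma>0$ by $3M_0(1-\gamma)^2=3M_0-\eps/2$. Let $v\ne0$ satisfy $M(v)\le M_0$ and $K(v)\le3M_0-\eps/2$. Put
\[
\tilde K=\min_\xi K(e^{i\xi\cdot x}v)=K(v)-M(v)^{-1}\Big|\int p(v)\Big|^2 .
\]
Applying \eqref{GN} to the minimizing boost gives $\|v\|_4^4\le\frac43(1-\gamma)\tilde K$. By \eqref{Vid},
\begin{equation}\label{pos}
\cV_{\rm id}(v)=M(v)\big(2\tilde K-\tfrac32P(v)\big)\ge\gamma M(v)\|v\|_4^4 .
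\end{equation}

For $0<\eta<1$, choose a smooth radial $\zeta$ with $0\le\zeta\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge1+\eta$. Let $v_{r,y}=\zeta((\cdot-y)/r)u$. Integration by parts gives
\[
K(v_{r,y})=\int\zeta^2((x-y)/r)|\nabla u|^2dx+O_\eta(r^{-2}),
\]
so \eqref{pos} applies to $v_{r,y}$ for large $r$. Let $\Phi_1=\zeta^2*\zeta^2$, and note that $|\Phi_1-\zeta^4*\zeta^2|\lesssim\eta$. Integrating \eqref{pos} against $r^{-3}dy$, we obtain
\begin{equation}\label{loc}
\begin{split}
\iint\Phi_1\Big(\frac{x-x'}r\Big)&\Big[\big(2|\nabla u|^2-\tfrac32G(u)\big)(x)\rho(x')-2p(x)\cdot p(x')\Big]\\
&\ge c\gamma\,\mathcal I(u)-C\eta-C_\eta r^{-2},
\end{split}
\end{equation}
where $\mathcal I(u)=\iint_{|x-x'|\le1}|u(x)|^4|u(x')|^2$.

Now take
\[
\Phi(x)=\frac1{\log R}\int_R^{R^2}\Phi_1(x/r)\frac{dr}r,\qquad\Psi=x\Phi .
\]
Then $\partial_k\Psi_j=\delta_{jk}\Phi+O_\eta(1/\log R)$ and $\Delta\dv\Psi=O_\eta(R^{-2})$, uniformly in $x$. Averaging \eqref{loc} in $r$ and comparing with \eqref{V} gives
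\[
\frac d{dt}B_\Psi(u)\ge c\gamma\,\mathcal I(u)-C\eta-\frac{C_\eta}{\log R},\qquad|B_\Psi(u)|\lesssim R^2 .
\]
Integrate over $[0,T]$, and let $T\to\infty$, $R\to\infty$ and $\eta\to0$, in this order. We get $T^{-1}\int_0^T\mathcal I(u)\,dt\to0$.

Partition $\R^3$ into cubes $\mathcal C_k$ of side $1/2$, and let $a_k=\int_{\mathcal C_k}|u|^4$. H\"older's and Sobolev's inequalities give $a_k^2\lesssim\int_{\mathcal C_k}|u|^2$ and $a_k^{1/2}\lesssim\|u\|_{H^1(\mathcal C_k)}^2$. Hence $a_k^3\lesssim\mathcal I(u)$ and $\|u\|_4^4\lesssim\sup_ka_k^{1/2}\lesssim\mathcal I(u)^{1/6}$. The time averages of $\|u\|_4^8$ therefore tend to zero. For each $l>0$ we can thus find $T_n\to\infty$ with $\|u\|_{X([T_n-l,T_n])}\to0$.

For $t\ge T_n$, write
\[
e^{i(t-T_n)\Delta}u(T_n)=e^{it\Delta}u_0+i\Big(\int_0^{T_n-l}+\int_{T_n-l}^{T_n}\Big)e^{i(t-s)\Delta}F(u(s))\,ds .
\]
The first and last terms tend to zero in $X([T_n,\infty))$, the last by \eqref{HLS}. The middle term is a difference of two free waves of mass $M_0$, so it is bounded in $L^2$. By the dispersive estimate it is $O((t-T_n+l)^{-1/2})$ in $L^\infty$. By interpolation, its $X([T_n,\infty))$ norm is $O(l^{-1/8})$. Taking $l$ and then $n$ large, we conclude by Lemma \ref{small}.
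\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
By \eqref{m1} and \eqref{m2}, it suffices to show that $\delta<\delta_0$ on $[t_1,t_2]$ when $\eps$ is small. Suppose not. After time translations, we have $\eps_n\to0$, solutions $u_n$ with $M(u_n)=M_0$ and $E(u_n)\le E_0+\eps_n^2$, and times $-T_n<0<s_n$ such that
\[
\kappa_n(-T_n)=\kappa_n(s_n)=-\eps_n,\qquad\kappa_n(0)=-\delta_0,\qquad-\delta_0\le\kappa_n\le-\eps_n\ \text{ on }[-T_n,0].
\]
By \eqref{m2} and Gronwall's inequality, $\delta_0\lesssim\eps_ne^{CT_n}$, so $T_n\to\infty$. By \eqref{Ddelta}, after translation and extraction, $e^{iT_n}u_n(-T_n)\to\Theta\in\cG$ in $H^1$. Proposition \ref{mod} then gives
\begin{equation}\label{back}
\int_{-T_n}^0\delta_n\lesssim1,\qquad\|e^{-it}u_n(t)-\Theta\|\lesssim\delta_n(t)+o(1)\quad(-T_n\le t\le0).
\end{equation}

On $[-T_n,0]$, the functions $u_n$ are bounded in $H^1$ and $\partial_tu_n$ are bounded in $H^{-1}$. By the Arzel\`a--Ascoli and Rellich theorems, a subsequence converges weakly in $H^1$, for every $t\le0$, to a weak solution $U\in L^\infty((-\infty,0];H^1)$. By uniqueness, $U$ is a strong solution. By \eqref{back} and Fatou's lemma, $\|e^{-it}U(t)-\Theta\|$ is integrable on $(-\infty,0)$. The conservation laws then force $M(U)=M_0$ and $E(U)=E_0$.

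It follows that $u_n(t)\to U(t)$ strongly in $L^2$, hence in $L^4$, for each $t\le0$. Since $\limsup E(u_n)\le E(U)$, the convergence is strong in $H^1$. So $\delta(U(t))\le\delta_0$ for $t\le0$, and $\kappa(U(0))=-\delta_0$. Proposition \ref{stay}, in reversed time, shows that
\[
U(x,t)=w\,\overline{Q^-}(x-y,t_0-t)
\]
for some $w,y,t_0$. In particular, $U$ is global, it scatters forward, and $\kappa(U(t))<0$ for all $t$.

If a subsequence of $s_n$ converges to some $s$, continuous dependence gives $\kappa(U(s))=0$, a contradiction. So $s_n\to\infty$. By Lemma \ref{small} and continuous dependence, there is $T$ such that $\|u_n\|_{X([T,\infty))}\le\frac12\|Q\|_4$ for all large $n$. On the other hand, $D(u_n(s_n))\to0$ by \eqref{Ddelta}, so Lemma \ref{unit} gives $\|u_n\|_{X([s_n,s_n+1])}\to\|Q\|_4$. This is again a contradiction.
\end{proof}

\section{Proofs of the main results}\label{S8}

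\begin{proof}[Proof of Theorem \ref{T2}]
(i) Each time in $[t_1,t_2]$ at which $\delta>\eps$ lies in a subinterval to which Proposition \ref{high}(ii) or Proposition \ref{low}(ii) applies. Hence $\delta\lesssim\eps$ on $[t_1,t_2]$, and \eqref{Ddelta} gives $D\lesssim\eps$. This defines $C_*$. We decrease $\eps_0$ so that $C_*\eps_0\le\min\{\delta_0,d_0\}$.

(ii) If $\delta(t_n)\le\eps$ along a sequence $t_n\uparrow T^*$, then (i) bounds $u$ near $T^*$, and $u$ is trapped. Otherwise, either $\kappa>\eps$ or $\kappa<-\eps$ near $T^*$, and Proposition \ref{high}(i) or Proposition \ref{low}(i) applies. The cases are exclusive, because $\|u(t)\|_4\gtrsim1$ for large $t$ along a trapped solution.
\end{proof}

This proof also shows that a trapped solution has $\delta\le\eps$ at arbitrarily large times.

\begin{proof}[Proof of Theorem \ref{T1}]
Rescale so that $M(u)=M_0$ and $E(u)=E_0$. If $\kappa$ vanishes at some time, \eqref{Ddelta} with $\eps=0$ gives the conclusion of (ii). Otherwise $\kappa$ has constant sign, and we apply Theorem \ref{T2} with $\eps=\eps_0$. If $u$ is trapped in either direction, Proposition \ref{stay} shows that $u=wQ^\pm$ up to symmetries, with the sign of $\kappa$.

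Suppose that $u$ is trapped in neither direction. If $\kappa<0$, then $u$ is bounded in $H^1$, so it is global and scatters in both directions. If $\kappa>0$, scattering is impossible, since it would force $K\to2E_0<3M_0$. So $u$ blows up in finite time in both directions.
\end{proof}

For Theorem \ref{T3} we need to compare two trapped solutions.

\begin{lemma}\label{cone}
For every $A>0$ there is $d>0$ with the following property. Suppose that the solutions $u,v$ stay within distance $d$ of $\cG$ for all $t\ge0$, and that $u(0),v(0)$ are within distance $d$ of the same $\Theta\in\cG$. Then
\[
A|\ell_\Theta(v(0)-u(0))|\le\|v(0)-u(0)\| .
\]
\end{lemma}

\begin{proof}
We may assume $A\ge8C_1$. Fix $T$ with $e^{e_0T}\ge8\max\{1,C_1(1+T)\}$. Let $r>0$ be small in terms of $A$ and $T$, and put $d=r^2$. Choose $\Theta_n\in\cG$ within $d$ of $u(nT)$, with $\Theta_0=\Theta$. Set $z_n=v(nT)-u(nT)$ and $l_n=|\ell_{\Theta_n}(z_n)|$. Suppose, for a contradiction, that $\|z_0\|<Al_0$.

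If $\|z_n\|\le r$, smooth dependence on the data gives
\[
z_{n+1}=e^{iT}S_{\Theta_n}(T)z_n+O_T(r\|z_n\|),\qquad\Theta_{n+1}=e^{iT}\Theta_n+O_T(d).
\]
Note that $\ell_{e^{iT}\Theta}(e^{iT}h)=\ell_\Theta(h)$. If also $\|z_n\|\le Al_n$, Lemma \ref{lin} yields
\begin{gather*}
l_{n+1}\ge(e^{e_0T}-C_TAr)\,l_n\ge\tfrac12e^{e_0T}l_n,\\
\|z_{n+1}\|\le\big(C_1(1+T)A+C_1e^{e_0T}+C_TAr\big)l_n\le\tfrac12Ae^{e_0T}l_n\le Al_{n+1}.
\end{gather*}
Thus $l_n$ grows geometrically until the first $n$ with $\|z_n\|>r$. At that step, $\|z_n\|\le C_Tr$ and $\|z_n\|\le Al_n$. Choose $\Theta'\in\cG$ within $d$ of $v(nT)$. Then $z_n=\Theta'-\Theta_n+O(d)$, so Lemma \ref{lin}(iii) gives $l_n=O_T(r^2)$. Hence $r\le C_T'Ar^2$, which is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $o(1)$ refers to $\eta\to0$, uniformly for $f\in\mathcal N$. We have
\[
\MK(sf)=(1+o(1))s^4,\qquad\ME(sf)=(3+o(1))s^4-(2+o(1))s^6 .
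\]
Hence there is $\tau=o(1)$ such that, for $|s-1|\ge\tau$, we have $\ME(sf)<1$ and $\MK(sf)-1$ has the sign of $s-1$. For these $s$, \eqref{GN} keeps $\MK(u(t))$ away from $1$. After rescaling, Propositions \ref{low}(i) and \ref{high}(i) give scattering for $s\le1-\tau$ and blow-up for $s\ge1+\tau$.

For $|s-1|\le\tau$, the rescaled data satisfy $\delta\le\eps$ and $E\le E_0+\eps^2$ for some $\eps=o(1)$. The scattering values of $s$ form an open set, by Lemma \ref{small}. So do the blow-up values. Indeed, a rescaled solution that blows up has $\kappa>C_*\eps$ at some positive time, and so do nearby ones. By Theorem \ref{T2}(i) these never return to $\{\delta\le\eps\}$, and Proposition \ref{high}(i) applies. By connectedness, some $s$ is trapped. For every trapped $s$, Theorem \ref{T2}(i) shows that the solution stays within $o(1)$ of $\cG$ for all $t\ge0$. This remains true after undoing the rescaling, whose factor is $1+o(1)$.

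Let $f,f'\in\mathcal N$ with $\|f-f'\|\le\eta$, and let $s,s'$ be trapped values for them. Choose $\Theta\in\cG$ within $\eta$ of $f$. Apply Lemma \ref{cone}, with $A=8\|Q\|/c_0$, to the difference $s'f'-sf=(s'-s)f+s'(f'-f)$. Since $|\ell_\Theta(f)|\ge c_0/2$ and $\|f\|\le2\|Q\|$, we obtain
\[
\tfrac12c_0|s-s'|\le\tfrac14c_0|s-s'|+C\|f-f'\| .
\]
Taking $f'=f$ shows that the trapped value $\mu(f)$ is unique. The same inequality and the boundedness of $\mu$ show that $\mu$ is Lipschitz. By connectedness, all $s<\mu(f)$ scatter and all $s>\mu(f)$ blow up. Clearly $\mu=1$ on $\cG$.

Let $\mu_-$ be the corresponding function for negative times. Denote the three behaviors by S, T, B, and list the backward one first. For $f\in\cG$ we have $\mu=\mu_-=1$, which gives SS, TT and BB. For $f=wQ^-(t_0)$ with $t_0$ large, we have $\mu(f)=1<\mu_-(f)$. The choices $s=1$, $1<s<\mu_-(f)$ and $s=\mu_-(f)$ give ST, SB and TB. The function $f=w\overline{Q^-}(t_0)$ gives TS, BS and BT. These data approach $\cG$ as $t_0\to\infty$.
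\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
By \cite[Theorem 1.1, items 1, 3 and 6]{Bec}, the stated decomposition holds for every solution of \eqref{scalar} in $L^\infty_t\dot H^{1/2}$ that stays sufficiently close in $\dot H^{1/2}$ to the manifold of ground state solitons for all $t\ge0$, and satisfies
\[
\sup_{t\ge0}\,\inf_{\theta,y}\|u(t)-e^{i\theta}u(\cdot+y,0)\|_{\dot H^{1/2}}<2\|Q\|_{\dot H^{1/2}} .
\]
After a time translation, a trapped solution stays within $C_*\eps$ of $\{e^{i\theta}Q(\cdot-y)\}$ in $H^1$. So these hypotheses hold if $\eps_0$ is small.
\end{proof}

Beceanu's theorem relies on spectral information that is in part computer-assisted. It is not used in Theorems \ref{T1}--\ref{T3}.

\begin{re}\label{sharp}
The Galilean boost of $we^{it}Q$ with frequency $\xi$ has energy $E_0+M_0|\xi|^2/2$, and $D(t)\gtrsim|\xi|$ for all $t$ by \eqref{easy}. So the order $\eps$ in Theorem \ref{T2} cannot be improved.

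Corollary \ref{C4} fails for \eqref{beta} with $\beta>1$. Standing waves $(e^{it}\phi_1,e^{i\omega t}\phi_2)$ with real profiles solve
\[
\Delta\phi_1-\phi_1+(\phi_1^2+\beta\phi_2^2)\phi_1=0,\qquad\Delta\phi_2-\omega\phi_2+(\phi_2^2+\beta\phi_1^2)\phi_2=0 .
\]
At $\omega=1$ and $\phi_1=\phi_2=(1+\beta)^{-1/2}Q$, the linearization splits into $-L_+$ and $-(1-\Delta-\frac{3-\beta}{1+\beta}Q^2)$. Both operators are invertible on radial functions, the second because $\frac{3-\beta}{1+\beta}<1$. The implicit function theorem gives solutions for $\omega$ near $1$, which are trapped and arbitrarily close to the threshold. If $|\phi_1|=|\phi_2|$, testing the equations against $\phi_1$ and $\phi_2$ forces $\omega=1$. So for $\omega\ne1$, the norm $\big\||u_1(t)|-|u_2(t)|\big\|_3$ is a positive constant. This norm tends to zero for any sum of a rescaled and boosted ground state, a free wave, and an error vanishing in $\dot H^{1/2}$.
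\end{re}

\end{document}
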